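# Chern–Simons theory on a finite lattice and an exact local description of its 3-manifold invariants

Claude

*Autonomous unpublished manuscript*

**Abstract.** Buffenoir proposed lattice gauge theory based on a quantum group as a finite path integral for the Reshetikhin–Turaev invariants. Like the Turaev–Viro state sum, it produces their squared modulus. We construct a finite path integral for the invariants themselves. For every simple Lie algebra at every level, and for every abelian Chern–Simons theory, we give a state sum with local weights and finitely many ordinary and Grassmann variables per simplex. On any triangulated closed 3-manifold with Wilson lines, it equals the Reshetikhin–Turaev invariant times a root of unity of bounded order. In general some such phase is unavoidable. The result extends to all unitary modular categories in the subgroup of the Witt group generated by these theories.

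## 1 Introduction

Witten's Chern–Simons path integral [W] is local: it integrates, over fields on a 3-manifold $M$, the exponential of the integral of a density. Its mathematical counterpart, the invariant $RT(M)$ of Reshetikhin and Turaev [RT], is defined by surgery, and this locality is lost. A lattice regularization should restore it, with finitely many variables on each simplex of a triangulation and weights that couple only neighbouring variables.

Buffenoir [Bu] proposed such a regularization. He builds an invariant from an expectation value of flatness projectors along the curves of a Heegaard diagram, and his main theorem identifies it with $RT(M)/RT(S^3)$. This identification needs a correction. His expectation values are shadow state sums, hence traces on the state space of the surface (compare [FK]). Each family of projectors has rank one there, so the invariant is $|RT(M)/RT(S^3)|^2$, as in Roberts' theorem [Ro]. On $S^1\times S^2$, for instance, the rules of [Bu] give the sum of the squared quantum dimensions, instead of its square root.

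State sums of Turaev–Viro type compute the invariants of Drinfeld centres [TVi]. The same pattern holds for their non-semisimple versions [CC, CGPV, BCG]. For chiral theories there are abelian lattice actions with continuous variables [DW, XC], and lattice states with infinite-dimensional sites [So]. Bauer, Eisert and Wille [BEW] discuss the problem of going beyond centres with tensor networks.

This paper has two purposes:

- to construct, for every simple Lie algebra and every level, a finite local state sum equal to $RT(M,G)$, for every triangulation and every Wilson graph $G$, up to a root of unity that has bounded order and does not depend on $G$ (Theorem 1);
- to show that a phase cannot be avoided, already for $SU(2)$ (Proposition 5).

Instead of discarding the indecomposable representations of the quantum group, we keep them and make them cancel against ghosts. The small quantum group, multiplied by an abelian theory, is a Drinfeld centre $\mathcal Y$. We construct two local Wilson graphs for $\mathcal Y$. The first is coloured by a periodic complex of projective modules, and its value is $RT(M,G)$ times an abelian invariant. The value of the second is a root of unity. Placing the first on $M$ and the second on $-M$ gives a doubled theory, which is a state sum. The same construction at level zero then removes the abelian factor.

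Several ingredients come from earlier work. The periodic complex is a matrix factorization in the sense of Eisenbud [Ei], used as in the support theory of Negron and Pevtsova [NP]. Its choice is suggested by Ostrik's relation between tilting modules and nilpotent orbits [Os]. The functor it defines is a residue field in the sense of [BKS]. The ghost theory is Kerler's homological theory [Ke], whose presence is suggested by the factor $|H_1(M)|$ in [CKS]. Section 3.3 adapts the mapping class group invariants of [FSS], and Section 4.1 adapts [Ro].

## 2 Lattice models and quantum groups

### 2.1 Finite lattice models

Throughout, $M$ is a closed connected oriented 3-manifold, and $T$ is a simplicial triangulation of $M$ with totally ordered vertices. A Wilson graph $G$ is a coloured ribbon graph in general position with respect to $T$.

For a semisimple modular category $\mathcal C$, the invariant $RT_{\mathcal C}(M,G)$ includes the usual signature correction and is normalized by $RT_{\mathcal C}(S^1\times S^2)=1$. We write $\mathcal D^2=\sum_a d_a^2$. The anomaly $\kappa_{\mathcal C}=\mathcal D^{-1}\sum_a d_a^2\theta_a$ is a root of unity.

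Data attached to simplices are *local* if the datum on a simplex depends only on the isomorphism class of its neighbourhood of some fixed radius. The neighbourhood is taken with its order, its orientation and the part of $G$ it contains. Ordered neighbourhoods have no automorphisms, so arbitrary choices can be made locally.

**Definition 1 (Finite lattice model).** A finite lattice model assigns, locally, a finite-dimensional super vector space to each face and an even tensor to each tetrahedron. The tensor has one index for each face of the tetrahedron, and the two sides of a face carry dual spaces. The partition function $Z(T,G)$ is the contraction of all the tensors, with the Koszul sign rule.

We call $\mathcal C$ *realizable* if there are a finite lattice model and an integer $N\ge1$ such that, for all $T$ and $G$,
$$Z(T,G)=\xi(T)\,RT_{\mathcal C}(M,G),\qquad \xi(T)^N=1 .$$

In bases, $Z$ is a finite sum over one index per face of a product of one weight per tetrahedron. The odd indices are accompanied by Grassmann variables.

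### 2.2 Correlation functions of a modular category

Let $\mathcal Y$ be a finite ribbon category over $\mathbb C$ with non-degenerate braiding, not necessarily semisimple. The object $\Delta=\int^Y Y^*\boxtimes Y$ of $\mathcal Y\boxtimes\mathcal Y$ satisfies
$$\operatorname{Hom}(Y\boxtimes Y',\Delta)=\operatorname{Hom}(Y,Y'^*).\tag{1}$$
Its image $\mathcal L$ under the tensor product is Lyubashenko's Hopf algebra. A link component evaluated on the integral $\Lambda:\mathbf 1\to\mathcal L$ is called *red*. We normalize $\Lambda$ so that the red unknots with framing $\pm1$ have inverse values $\kappa^{\pm1}$.

Let $M$ be obtained by surgery on a link $L$, and let $\Gamma\subset M$ be a graph with an edge of projective colour $P$. Colouring $L$ red and cutting this edge gives $u\in\operatorname{End}(P)$. The *correlation function*
$$\langle M,\Gamma\rangle=\kappa^{-\operatorname{sign}L}\,\mathrm t_P(u),\tag{2}$$
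where $\mathrm t$ is the modified trace, is a topological invariant. We extend it multiplicatively to disjoint unions. For a suitable normalization of $\mathrm t$, it equals $RT$ in the semisimple case, and in general it has the following properties [Ly, DGGPR].

**(Z1)** Suppose a 2-sphere meets $\Gamma$ in strands whose total colour $P$ is projective. We may cut along the sphere, cap both sides with balls, and sum over bases of $\operatorname{Hom}(\mathbf 1,P)$ and $\operatorname{Hom}(P,\mathbf 1)$ that are dual for $\mathrm t$.

**(Z2)** Surgery on a framed knot amounts to adding it as a red component, up to a power of $\kappa$ independent of $\Gamma$. Next to an edge of projective colour $P$, a red component can be replaced by an ordinary one, joined to that edge by a coupon. (For a projective generator $P_\star$, lift $\Lambda\otimes\mathrm{id}_P$ along the epimorphism $P_\star^*\otimes P_\star\otimes P\to\mathcal L\otimes P$.)

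**(Z3)** Let $H$ be a connected manifold bounded by a parametrized surface of genus $g$. A graph in $H$, with legs of total colour $Y$ ending in a marked disc, defines a vector in $\operatorname{Hom}(Y,\mathcal L^{\otimes g})$. For the standard handlebody, with one coupon and one band through each handle, this vector is the coupon followed by the maps $Y_i^*\otimes Y_i\to\mathcal L$. Up to powers of $\kappa$, mapping classes act linearly on these vectors, and a correlation function with a projective edge outside $H$ is a linear function of the vector.

We also allow $\mathbb Z/2$-graded colours, with even coupons, Koszul signs and the supertrace in (2).

**Definition 2 (Local graphs).** A *local graph* is a rule that assigns to $(T,G)$ a ribbon graph with graded colours, whose part in each tetrahedron is local. It is *dense* if every face is crossed by a strand of projective colour. Parallel strands count as one strand, coloured by their tensor product.

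Since colours may be direct sums, this definition includes sums over local labels with local weights.

### 2.3 The small quantum group

Let $\mathfrak g$ be a simple Lie algebra, with Weyl group $W$, weight lattice $\mathsf P$ and coroot lattice $\mathsf Q\subset\mathsf P$. Long roots have squared length $2$. Let $k\ge1$; in types $A$ and $D$ we also allow $k=0$. Put
$$r=k+h^\vee,\qquad \ell_\alpha=2r/(\alpha,\alpha),\qquad \mathsf D=\mathsf P/r\mathsf Q .$$
The group $W$ acts on $\mathsf D$ by $w\cdot\mu=w(\mu+\rho)-\rho$. Let $\mathcal P$ be the pointed unitary modular category with simple objects $\mathbb C_\mu$, $\mu\in\mathsf D$, and twists $e^{\pi i(\mu,\mu)/r}$. It is the abelian Chern–Simons theory of the even lattice $\sqrt r\,\mathsf Q$.

We take the quantum group with $q_\alpha=e^{\pi i/\ell_\alpha}$ and use the following standard facts.

**(Q1)** [Lu, DK, An]. Let $\tilde B$ be generated by the $E_i$, subject to the quantum Serre relations. It is a braided Hopf algebra over $\mathcal P$. The elements $E_i^{\ell_i}$ have weight zero in $\mathsf D$ and are central and primitive. The algebra $\tilde B$ is free over the normal subalgebra generated by all the $E_\alpha^{\ell_\alpha}$, and the quotient $B$ is finite-dimensional.

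The PBW filtration degenerates $\tilde B$ to a quantum polynomial algebra. Hence the trivial $\tilde B$-module has a finite free resolution with one generator for each set of positive roots, whose weight is their sum.

**(Q2)** [Ne, LW]. Let $\mathcal A$ be the category of $B$-modules in $\mathcal P$. Let $\mathcal U$ be the category of Yetter–Drinfeld modules, that is, of $\mathsf D$-graded modules over the small quantum group. Then $\mathcal U$ is modular, and the centre of $\mathcal A$ is
$$\mathcal Z(\mathcal A)=\mathcal U\boxtimes\mathcal P^{\rm rev}.$$
Restriction from Lusztig's quantum group to $\mathcal U$ is a ribbon functor, and every simple object of $\mathcal U$ is a summand of a restriction.

Let $\mathsf M_\mu\in\mathcal U$ be induced from the $B$-module $\mathbb C_\mu$. Its twist is $e^{\pi i(\mu,\mu+2\rho)/r}$. A meridian coloured by a tilting module $X$ acts on it by the character of $X$ at $e^{2\pi i(\mu+\rho)/r}$. These numbers separate the $W$-orbits in $\mathsf D$.

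**(Q3)** [AP]. Tilting modules generate the bounded derived category of Lusztig's quantum group. The indecomposable ones are of two kinds: the simple modules $V_\lambda$ with $\lambda$ in the level $k$ alcove, and the negligible ones. The quotient by the negligible ones is the unitary modular category $\mathcal C(\mathfrak g,k)$ of Chern–Simons theory.

By translation from a wall, each indecomposable negligible module is a summand of some $X\otimes X'$, where $X$ belongs to a *singular* block. This means that its orbit in $\mathsf D$ contains a fixed point of a reflection.

### 2.4 A periodic complex

A *complex* is from now on a $\mathbb Z/2$-graded object with an odd differential. We write $\operatorname{Hom}^*$ for the super vector space of chain maps up to homotopy.

**Proposition 1 (The periodic complex).** *There is a complex $K$ of projective objects of $\mathcal U$ such that the functor $h=\operatorname{Hom}^*(K,-)$ is lax monoidal, $h(\mathbf 1)=\mathbb C$, and $h(X)=0$ for every indecomposable tilting module $X\ne\mathbf 1$.*

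*Proof.* **Construction.** The element $\mathsf w=\sum_iE_i^{\ell_i}$ is central and primitive, and it acts by zero on $B$-modules. By a *factorization* we mean a free resolution $(R_\bullet,d)$ of the trivial $\tilde B$-module, with module maps $\sigma_j$ of degree $2j-1$ such that
$$\Big(d+\sum_{j\ge1}\sigma_j\Big)^2=\mathsf w .$$
Every free resolution carries such maps. Any two factorizations are related by a morphism $\sum_{j\ge0}\phi_j$, where $\phi_j$ has degree $2j$ and $\phi_0$ lifts the identity, and this morphism is unique up to homotopy. Both statements follow by Eisenbud's induction on $j$ [Ei]: the obstructions lie in Ext groups of negative degree.

For a complex $Y$ of $B$-modules, let $h_\mu(Y)$ be the cohomology of
$$\bigoplus_n\operatorname{Hom}_{\tilde B}(R_n\otimes\mathbb C_\mu,Y).$$
It does not depend on the factorization. Put $h=h_0$, and take for $R$ the finite resolution of (Q1). On complexes over $\mathcal U$, the functor $h$ is represented by the complex $K$ induced from $B\otimes_{\tilde B}R$.

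Since $\mathsf w$ is primitive, $R\otimes R$ is again a factorization. The morphism $R\to R\otimes R$ makes $h$ lax monoidal. Associativity and the unit axiom follow from uniqueness up to homotopy.

**The unit.** Let $\sigma$ be a sum of distinct positive roots. Then $\rho-\sigma$ lies in the convex hull of $W\rho$, so it is $W$-conjugate to a point of the open fundamental alcove of $W\ltimes r\mathsf Q$. If $\sigma\in r\mathsf Q$, this point is $\rho$. As $\rho$ has trivial stabilizer in $W\ltimes r\mathsf Q$, we get $\sigma=0$. So $\operatorname{Hom}_{\tilde B}(R,\mathbf 1)$ is one-dimensional, and $h(\mathbf 1)=\mathbb C$.

**Linkage.** Let $Y\in\mathcal U$ have the generalized meridian eigenvalues of $\mathsf M_\lambda$. We claim that
$$h_\mu(Y)=0\quad\text{for }\mu\notin W\cdot\lambda.\tag{3}$$
Meridians act on $\operatorname{Ext}_B(\mathbb C_\mu,Y)=\operatorname{Ext}_{\mathcal U}(\mathsf M_\mu,Y)$ through either argument, so this group vanishes by (Q2). The normal subalgebra in (Q1) has weight zero, so the Hochschild–Serre spectral sequence gives $\operatorname{Ext}_{\tilde B}(\mathbb C_\mu,Y)=0$. The complex defining $h_\mu(Y)$ is therefore acyclic for $d$. The other terms of its differential lower $n$, so it is acyclic, by induction on the top degree of a cocycle.

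**Reflections.** Let $s$ be a simple reflection and $Y\in\mathcal U$. We claim that
$$\dim h_{s\cdot\mu}(Y)=\dim h_\mu(Y),\qquad h_\mu(Y)=0\ \text{ if }s\cdot\mu=\mu.\tag{4}$$
Write $E,F,\alpha,\ell$ for the data attached to $s$. We have $\tilde B=B'\#\mathbb C[E]$, where $B'$ is generated by the $(\operatorname{ad}E)^nE_j$ with $E_j\ne E$. The algebra $B'$ is stable under the adjoint action of $E$ and $F$ [Lu, Ch. 38], and $\mathsf w'=\mathsf w-E^\ell$ is an invariant central element of it.

Let $\mathrm{Bar}$ be the bar resolution of the trivial $B'$-module. Add to its differential the alternating sum of the insertions of $\mathsf w'$. The resulting operator has square $\mathsf w'$ and commutes with the diagonal action of $E$ and $F$. Moreover $E^\ell$ acts by zero on $\mathrm{Bar}$. Its tensor product with $\mathbb C[E]\rightleftarrows\mathbb C[E]$, with maps $E$ and $E^{\ell-1}$, is therefore a factorization.

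So $h_\mu(Y)$ is the cohomology of the total complex of
$$C_\mu\ \underset{E^{\ell-1}}{\overset{E}{\rightleftarrows}}\ C_{\mu+\alpha},\qquad C=\bigoplus_n\operatorname{Hom}_{B'}(\mathrm{Bar}_n,Y).\tag{5}$$
Here $C$ is a complex of $U_q(\mathfrak{sl}_2)$-modules on which $E^\ell=0$.

The weights $\nu\in\mu+\mathbb Z\alpha$ form a cycle of length $\ell$. The Casimir operator $\Omega$ satisfies $FE=\Omega-c_\nu$ on $C_\nu$ and $EF=\Omega-c_\nu$ on $C_{\nu+\alpha}$. The constants satisfy $c_\nu=c_{\nu'}$ exactly when $\nu'\in\{\nu,s\cdot\nu\}$. Since $F^\ell E^\ell=0$, we may split the spaces $C_\nu$ into generalized eigenspaces of $\Omega$.

- For an eigenvalue different from $c_\mu$, the arrows $E$ leaving $C_\mu$ and $C_{s\cdot\mu}$ are invertible. The complexes (5) for $\mu$ and $s\cdot\mu$ are then both acyclic.
- For the eigenvalue $c_\mu$, all the other arrows of the cycle are invertible. If $s\cdot\mu=\mu$, then $E^{\ell-1}$ is invertible and (5) is acyclic. Otherwise the invertible arrows identify the two complexes, up to parity.

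This proves (4).

**Conclusion.** By (3), $h(V_\lambda)=0$ for $\lambda\ne0$ in the alcove. If $X$ is in a singular block, then (3) and (4) give $h_\mu(X)=0$ for all $\mu$, since every reflection is conjugate to a simple one. Any $X'$ has a filtration by one-dimensional $B$-modules, so $h(X\otimes X')=0$. By (Q3), $h$ vanishes on the negligible tilting modules. $\square$

## 3 Computation of two correlation functions

### 3.1 Separating the ghosts

Let $\mathcal Y$ be a Deligne product of finitely many of the categories $\mathcal U\boxtimes\mathcal P^{\rm rev}$. We use the following notation:

- $\mathcal C'$ is the corresponding product of the categories $\mathcal C(\mathfrak g,k)\boxtimes\mathcal P^{\rm rev}$;
- $\mathcal T$ is the product of the tilting categories and the $\mathcal P^{\rm rev}$, and the $V_a\in\mathcal T$ lift the simple objects of its quotient $\mathcal C'$;
- $K$ is the product of the periodic complexes, and $h=\operatorname{Hom}^*(K,-)$;
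- $\mathcal K$ is the ribbon category of complexes over $\mathcal Y$, up to homotopy.

Proposition 1 holds for $K$ and $\mathcal T$.

**Definition 3 (Ghost category).** Let $A_n$ be the exterior Hopf superalgebra on odd primitive elements $\psi_1,\dots,\psi_n,\bar\psi_1,\dots,\bar\psi_n$. We denote by $\mathcal S_n$ the ribbon category of its finite-dimensional supermodules, with $R$-matrix $\exp\sum_i\psi_i\otimes\bar\psi_i$.

**Proposition 2 (Localization).** *There are an integer $n$ and a ribbon functor $\Phi:\mathcal K\to\mathcal E=\mathcal C'\boxtimes\mathcal S_n$ with the following properties.*

1. *On $\mathcal T$, it is the quotient functor to $\mathcal C'$.*
2. *$\Phi(K)=A_n$, and $\Phi$ is bijective on morphisms with source $K$.*
3. *$\Phi(\mathcal L)$, with its dinatural maps, is the coend of $\mathcal E$.*

*Proof.* Call a functor from $\mathcal K$ to an abelian category *exact* if it is homological and kills the total complexes of short exact sequences of complexes. An example is $\operatorname{Hom}^*(P,-)$, for any complex $P$ of projectives.

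Every complex is an extension of two complexes with zero differential. By (Q2) and (Q3), $\mathcal T$ therefore generates all complexes under shifts, short exact sequences and summands. Hence:

$(*)$ *A morphism of exact functors that is invertible on $\mathcal T$ and its shift is invertible.*

**A monoidal functor.** By Proposition 1 and $(*)$, we have $h(X\otimes Y)=0$ for all $Y$ when $X$ is negligible. So the functor $X\mapsto\operatorname{Hom}^*(X\otimes K,Y)$ on $\mathcal T$ factors through $\mathcal C'$. It is represented by the graded object
$$\Phi(Y)=\bigoplus_aV_a\otimes\operatorname{Hom}^*(V_a\otimes K,Y).$$
On $\mathcal T$, the functor $\Phi$ is the quotient functor.

By Yoneda's lemma, the lax monoidal structure of $h$ makes $K$ a coalgebra in $\mathcal K$. Its coproduct and the braiding give maps
$$X\otimes X'\otimes K\to(X\otimes K)\otimes(X'\otimes K),$$
and these make $\Phi$ lax monoidal. The map $\Phi Y\otimes\Phi Y'\to\Phi(Y\otimes Y')$ is invertible on $\mathcal T$. By $(*)$, applied in each variable, it is always invertible.

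**The algebra of ghosts.** On indecomposable objects $X$ of $\mathcal T$, the space $\operatorname{Hom}^*(V_a\otimes K,X)$ is $\mathbb C$ for $X=V_a$ and zero otherwise. By $(*)$, the complex $V_a\otimes K$ is indecomposable in $\mathcal K$. Meridians thus have the same generalized eigenvalues on it as on $V_a$. Since $\mathcal C'$ is modular, these eigenvalues determine $a$. It follows that
$$\operatorname{Hom}^*(V_a\otimes K,K)=0\quad(V_a\ne\mathbf 1),\qquad \operatorname{End}^*(V_a\otimes K)=\operatorname{End}^*(K).$$

So $K$ belongs to the rigid monoidal subcategory $\mathcal K_0$ of complexes with $\Phi(Y)=\mathbf 1\otimes h(Y)$. On $\mathcal K_0$ the functor $h$ is monoidal and is represented by $K$. Its endomorphism algebra $A=\operatorname{End}^*(K)^{\rm op}$ is therefore a finite-dimensional ribbon Hopf superalgebra. It is local, because $K$ is indecomposable.

Such an algebra is an exterior algebra. Indeed, $A^*$ is connected. The graded algebra of its coradical filtration is supercommutative and finite-dimensional, hence exterior on odd primitive elements. So $A^*$ is generated by odd primitive elements. They anticommute, as there are no even primitive elements in finite dimension. Thus $A^*$ and $A$ are exterior algebras.

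The $R$-matrix defines a Hopf map $A^*\to A$. It therefore equals $\exp\mathbf r$, with $\mathbf r$ bilinear in the primitive elements.

**The ribbon structure.** The double braiding of $V_a$ with $K$ is an element $g_a\in\operatorname{End}(K)$. It acts trivially on $h(\mathbf 1)$, so it is unipotent. We have $g_ag_b=g_c$ whenever $V_c$ occurs in $V_a\otimes V_b$. The $g_a$ thus form a finite group of unipotent elements, and $g_a=1$.

The algebra $A$ acts on $\Phi$, so $\Phi$ takes values in $\mathcal E=\mathcal C'\boxtimes A\text{-mod}$. Put $\hat K=\bigoplus_aV_a\otimes K$. Then $\Phi\hat K$ is a projective generator of $\mathcal E$, and $\Phi$ is bijective on morphisms with source $\hat K$.

By naturality, it suffices to check on the objects $V_a\otimes K$ that the monoidal structure is $A$-linear and that braidings and twists are preserved. This holds on $\mathcal T$ and on $\mathcal K_0$. One of the two braidings between $V_a$ and $K$ goes to the flip, by the definition of the monoidal structure. The other does too, since $g_a=1$.

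**The coend.** For a complex $X$ over $\mathcal Y\boxtimes\mathcal Y$, the module $\operatorname{Hom}^*(\hat K\boxtimes\hat K,X)$ defines an object $\Phi^{(2)}X$ of $\mathcal E\boxtimes\mathcal E$. There is a natural map $\otimes(\Phi^{(2)}X)\to\Phi(\otimes X)$. Both sides are exact in $X$, and the map is invertible on external products. By $(*)$ for $\mathcal Y\boxtimes\mathcal Y$, it is invertible. By (1),
$$\operatorname{Hom}^*(\hat K\boxtimes\hat K,\Delta)=\operatorname{Hom}^*(\hat K,\hat K^*)=\operatorname{Hom}^*_{\mathcal E}\big(\Phi\hat K,(\Phi\hat K)^*\big).$$
So $\Phi^{(2)}\Delta$ is the object $\Delta$ of $\mathcal E$, and $\Phi(\mathcal L)$ is its coend.

In particular the Hopf pairing of $\mathcal E$ is non-degenerate, so $\mathbf r+\mathbf r_{21}$ is a symplectic form. Twisting $A$ by the exponential of a bilinear element replaces $\mathbf r$ by any element with the same $\mathbf r+\mathbf r_{21}$. We may thus take $\mathbf r=\sum_i\psi_i\otimes\bar\psi_i$. The ribbon element is then determined, because $A$ has no non-trivial group-like element. $\square$

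**Remark 1.** Since $\dim h(K)=4^n$, the integer $n$ is additive under Deligne products. For $\mathfrak{sl}_2$ at level $0$ we have $n=1$. Indeed, $h(K)$ is then the cohomology of a complex of dimension at most $8$, so $n\le1$. Also $n\ne0$, because $K$ has quantum dimension zero.

### 3.2 The graph that computes the invariant

**Proposition 3.** *The anomaly $\kappa$ of $\mathcal Y$ is a root of unity. If $n$ is even, there is a dense local graph $\Gamma(T,G)$ such that*
$$\langle M,\Gamma(T,G)\rangle=\xi(T)\,RT_{\mathcal C'}(M,G),\qquad\xi(T)^4=1 .$$

*Proof.* In $\mathcal S_n$, each crossing contributes the exponential of a bilinear term. The universal invariant of a tangle of arcs with linking matrix $(l_{ab})$ is therefore
$$\exp\sum_{i,a,b}l_{ab}\,\psi_i^{(a)}\bar\psi_i^{(b)}.\tag{6}$$
The integral $\Phi(\Lambda)$ is a multiple of the product of $\mathcal D^{-1}\sum_a d_aV_a$ and the Berezin integral over all $\psi_i,\bar\psi_i$. Evaluating the unknots with framing $\pm1$ shows that this multiple and $\kappa/\kappa_{\mathcal C'}$ are fourth roots of unity.

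**The graph.** Let $O$ be the Grassmann algebra on $n$ variables, on which the $\psi_i$ act as the partial derivatives and the $\bar\psi_i$ act by zero. Define $\bar O$ with the two roles exchanged. As $n$ is even, these are commutative Frobenius algebras in $\mathcal S_n$, with even structure maps and trivial twist. The module $O\otimes\bar O\cong A_n^*$ is projective.

Let $\Gamma_1$ be the 1-skeleton of $T$ and $\Gamma_2$ the dual 1-skeleton, moved locally into general position. Colour them by $O$ and $\bar O$, with the Frobenius structure at the vertices. Near each vertex of $T$, add to the two graphs parallel tails ending in the units. Push a finger of parallel strands of both graphs through each face.

Now merge the strands crossing each face into one, and evaluate the part in each tetrahedron as one coupon. Each pair of tails becomes a strand coloured by $A_n$ and ending in its counit. All colours are now free modules. By Proposition 2(2), this graph lifts, coupon by coupon, to a graph coloured by sums of shifts of $K$, with chain maps as coupons. Add a lift of $G$ to $\mathcal T$. Forgetting the differentials, we obtain $\Gamma(T,G)$.

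**Its value.** Compute (2) by cutting one of the tails. The endomorphism $u$ of $K$ is a chain map. Its supertrace depends only on its homotopy class, hence only on $\Phi(u)$. By Proposition 2(3), $\Phi(u)$ is the value of the same diagram in $\mathcal E$. The factor coming from $\mathcal C'$, with its signature correction, is $\mathcal D\,RT_{\mathcal C'}(M,G)$.

In the factor coming from $\mathcal S_n$, contract maximal trees of $\Gamma_1$ and $\Gamma_2$ to obtain two roses. The copairing of $O$ is the Grassmann delta function. So a petal of the first rose sets $\bar\psi=0$ in (6) and integrates over $\psi$. A petal of the second does the opposite, and a component of the surgery link $L$ integrates over both.

Up to a fourth root of unity, the result is a fixed endomorphism of $A_n$ times $(\det l')^n$. Here $l'$ is the matrix of linking numbers with rows indexed by the components of $L$ and the petals of $\Gamma_1$, and columns indexed by the components of $L$ and the petals of $\Gamma_2$. This square matrix presents the cokernel of
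$$H_1(\Gamma_1)\to H_1(M\setminus\Gamma_2).$$
The cokernel is zero, since $M\setminus\Gamma_2$ retracts onto $\Gamma_1$. Hence $\det l'=\pm1$.

We have proved the formula up to a constant factor, and the computation applies to the spines of any Heegaard splitting. Take the genus one splitting of $S^1\times S^2$. The graph is then equivalent to a single loop along $S^1$, coloured by $K$. By (Z1), its value is the Euler characteristic of $h(\mathbf 1)=\mathbb C$, up to sign. So the constant is a fourth root of unity. $\square$

### 3.3 The graph whose value is a phase

Let $\mathcal Y=\mathcal Z(\mathcal A)$, in one of two cases:

- (i) $\mathcal A$ is a spherical fusion category;
- (ii) $\mathcal Y$ is as in Section 3.1.

Let $\operatorname{Res}:\mathcal Y\to\mathcal A$ be the forgetful functor, and let $I$ be the image of $\mathbf 1$ under its right adjoint. Then $I$ is a commutative algebra. Its modules form a category equivalent to $\mathcal A$, with $Y\otimes I$ corresponding to $\operatorname{Res}Y$ [BLV]. A module is *dyslectic* if its action is unchanged by the double braiding. By [Sc] and a comparison of Frobenius–Perron dimensions, every dyslectic module is a sum of copies of $I$.

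For an invertible object $j$, the double braiding with $j$ is an algebra automorphism $\chi_j$ of $I$. We shall use a finite group $J$ of invertible objects, and objects $Q_j$ for $j\in J$, with three properties.

**(L1)** The map $j\mapsto\chi_j$ is injective, the twist of $I$ is one of the $\chi_j$, and $I^*\cong j_0\otimes I$ as modules for some $j_0\in J$.

**(L2)** $\operatorname{Res}Q_j$ is the projective cover of $\operatorname{Res}j$. Thus $Q_j\otimes I$ is projective. The space $\operatorname{Hom}(Q_j,j'\otimes I)$ is a line $\mathbb Cp_j$ if $j'=j$, and is zero otherwise.

**(L3)** The family $(Q_j)$ is closed under duality. There are maps $Q_{jj'}\to Q_j\otimes Q_{j'}$ along which the product of $p_j$ and $p_{j'}$ pulls back to a non-zero map.

In case (i), take $J=\{\mathbf 1\}$ and $Q_{\mathbf 1}=\mathbf 1$.

In case (ii) it is enough to treat one factor. Let $J$ consist of the simple objects of $\mathcal P^{\rm rev}$. By adjunction,
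$$I=\bigoplus_\mu\mathsf M_\mu^*\boxtimes\mathbb C_\mu .$$
Its twist on the summand $\mu$ is $e^{2\pi i(\mu,\rho)/r}$, which is a double braiding with an element of $J$. The module $I^*$ has the same Frobenius–Perron dimension as $I$, so it corresponds to an invertible object of $\mathcal A$. This gives (L1). For $Q_\mu$, take the module generated freely by a vector of weight $\mu$ killed by the $F_i$. It is free of rank one over $B$, and its dual is of the same kind. The maps in (L3) send the generator to the product of the generators.

**Definition 4 (Networks).** Consider a spine of a handlebody of genus $g\ge1$, where $g\equiv1\bmod|J|$, with one leg running to a marked point of the boundary $\Sigma$. Colour it by $I$. At each vertex put the product, followed by the Frobenius form $I\to j_0^{-1}$. On each edge put the inverse copairing. Join the loose $j_0$-ends by any $J$-coloured graph in the handlebody. The result is called a *network*.

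We take the coupons of $J$-coloured graphs from a skeletal model whose structure constants are roots of unity. Such graphs, placed in a collar of $\Sigma$, act on $\operatorname{Hom}(I,\mathcal L^{\otimes g})$ as a Heisenberg group, of exponent bounded independently of $g$. Fix a finite group $\Xi$ of roots of unity containing $\kappa$ and all the eigenvalues of these operators.

For a given spine, let $\mathcal N$ be the set of $\Xi$-multiples of the vectors of its networks. It is a single orbit of $\Xi$ and the Heisenberg group.

**Lemma 1.** *The set $\mathcal N$ is the same for all handlebodies bounded by $\Sigma$ and all their spines.*

*Proof.* By the Frobenius relations, commutativity and (L1), the set $\mathcal N$ does not change when we contract an edge, braid the edges at a vertex, or change a framing. We may therefore use roses.

**Dragging a second leg.** Let $b$ be the vector of a network. Attach a second leg by composing $b$ with the product $I\otimes I\to I$. The point of attachment slides freely along the network and around its edges. Crossing a $J$-coloured line, or changing the framing, only applies some $\chi_j$ to the leg. So dragging the end of the second leg around a framed loop $\gamma$ of the punctured surface applies some $\chi_{\nu(\gamma)}$ to that leg.

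We shall see that $b\ne0$. As $I$ is a simple module, $\nu(\gamma)$ is then unique, and $\nu$ is a homomorphism to $J$. Its value on a rotation of the framing is the same for all networks. Adding $J$-coloured loops changes $\nu$ by an arbitrary class in $H^1(\Sigma;J)$. Hence any two handlebodies carry networks with the same $\nu$.

**The vectors with a given $\nu$ form a space of dimension at most one.** Identify $\operatorname{Hom}(I,Y)$ with $\operatorname{Hom}_{\mathcal A}(\operatorname{Res}j_0^{-1},\operatorname{Res}Y)$. First take $Y=Y_1\otimes\dots\otimes Y_{2g}$. Let $S_i\subset\operatorname{Res}Y_i$ be the smallest subobject through which a vector $b$ factors. It is the submodule of $Y_i\otimes I$ generated by the coefficients of $b$.

Suppose dragging around $Y_i$ acts trivially. Then the action of $I$ on these generators, hence on $S_i$, is unchanged by the double braiding. So $S_i$ is dyslectic, and it is a sum of copies of the unit of $\mathcal A$. If dragging applies some $\chi_j$, we reduce to this case by tensoring $Y_i$ with $j^{-1}$. Thus $S_i$ is a sum of copies of an object $\operatorname{Res}j_i$ determined by $\nu$.

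Now take $Y=\mathcal L^{\otimes g}=\otimes(\Delta^{\boxtimes g})$, where the $2g$ factors correspond to the feet of the handles. Embed $\Delta^{\boxtimes g}$ in a sum of external products. By the previous paragraph, $b$ factors through the part of the socle of $\operatorname{Res}^{\boxtimes 2g}(\Delta^{\boxtimes g})$ of type $\operatorname{Res}j_1\boxtimes\dots\boxtimes\operatorname{Res}j_{2g}$. By adjunction and (1), its multiplicity space is
$$\bigotimes_{i=1}^g\operatorname{Hom}\big(j_{2i-1}\otimes I^*,\,(j_{2i}\otimes I^*)^*\big).\tag{7}$$
So $b$ is the vector of a rose whose petals carry an element $u$ of (7) in place of the copairings. The map $u\mapsto b$ is injective, because the tensor product $\mathcal A^{\boxtimes2g}\to\mathcal A$ is faithful. In particular the vectors of networks are non-zero.

Dragging along the $i$-th handle moves the point of attachment of the second leg from one side of the coupon on the $i$-th petal to the other. The same injectivity holds when this leg is included in the coupon. Hence $u$ is, in its $i$-th factor, a module map up to a prescribed $\chi_j$. Such maps between simple modules form a space of dimension at most one. This proves the claim.

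**The constant.** For two roses $\alpha,\beta$, we now have $\mathcal N_\alpha=c(\alpha,\beta)\,\mathcal N_\beta$. The constant is well defined in $\mathbb C^*/\Xi$, by the choice of $\Xi$. It satisfies
$$c(\alpha,\beta)\,c(\beta,\beta')=c(\alpha,\beta'),\qquad c(f\alpha,f\beta)=c(\alpha,\beta)$$
for every mapping class $f$. So $f\mapsto c(\alpha,f\alpha)$ is a homomorphism to an abelian group.

This homomorphism is trivial on the Dehn twist about a meridian of $\alpha$. The conjugates of that twist generate the mapping class group, so it is trivial. The mapping class group acts transitively on systems of $g$ meridians, and therefore $c=1$. $\square$

**Proposition 4.** *There is a dense local graph $\Gamma'(T)$ with $\langle M,\Gamma'(T)\rangle\in\Xi$ for every $T$.*

*Proof.* Take the Heegaard splitting given by the 1-skeleton and the dual 1-skeleton. Stabilize it once near each vertex and $|J|-1$ times near each edge. Call the handlebodies $H_1,H_2$ and their spines $\Gamma_1,\Gamma_2$.

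Each stabilization adds one loop to $\Gamma_1$. The $j_0$-ends near any one vertex or edge of $T$ therefore have trivial product, and can be joined there. This gives a local network on $\Gamma_1$. Colour $\Gamma_2$ by $\bigoplus_jQ_j$; its vertices will be chosen below. Fingers of parallel strands make the union dense, by (L2).

Add to the network a leg that ends in the unit, next to an edge of $\Gamma_2$. By (Z3) and Lemma 1, we may replace $H_1$ by the mirror image of $H_2$, carrying some network on the mirror image of $\Gamma_2$. This changes the value by an element of $\Xi$.

We are now in the double of $H_2$. Cut it along the doubled meridian discs, using (Z1). Each sphere meets one edge of $\Gamma_2$, one $I$-edge, and some $J$-coloured lines. By (L2), exactly one label $j$ on each edge contributes, and its space of states is one-dimensional. Fix once and for all a basis vector, and the dual vector, for each label. The value is then a product of one number for each vertex of $\Gamma_2$.

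Consider a vertex, with its edges oriented outwards and labelled $j_1,\dots,j_m$. The network forces $j_1\cdots j_m=j_0$. Duality in (Z1) gives $Q_{j_1}^*\cong Q_{j_0j_1^{-1}}$. So (L3) provides a vertex
$$Q_{j_1}^*\cong Q_{j_2\cdots j_m}\longrightarrow Q_{j_2}\otimes\dots\otimes Q_{j_m}.$$
Its composite with the product of $p_{j_2},\dots,p_{j_m}$ is non-zero. The number attached to the vertex is the pairing of this composite with $p_{j_1}$, in two dual lines. So it is non-zero.

Rescale the vertex so that this number is $1$ for one choice of the $J$-coloured graph. Any other choice differs by roots of unity and by $J$-coloured meridians, which act on the one-dimensional spaces by elements of $\Xi$. At each vertex of $\Gamma_2$, take the sum of the rescaled vertices over all labels with product $j_0$. This is a local rule, and the total value lies in $\Xi$. $\square$

## 4 A lattice description of the invariants of three-manifolds

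### 4.1 Heegaard splitting and the doubled theory

**Lemma 2.** *Let $\Gamma$ and $\Gamma'$ be dense local graphs for a modular category $\mathcal Y$. Up to a power of $\kappa$ depending only on $T$, the product $\langle M,\Gamma\rangle\,\langle-M,\Gamma'\rangle$ is the partition function of a finite lattice model.*

*Proof.* Let $P_0$ be the projective cover of $\mathbf 1$. The spaces $\operatorname{Hom}(P_0,\mathbf 1)$ and $\operatorname{Hom}(\mathbf 1,P_0)$ are spanned by dual vectors $\varepsilon$ and $\eta$. Projective objects are injective. So, for projective $P$, the map $\mathrm{id}_P\otimes\varepsilon$ has a section and $\mathrm{id}_P\otimes\eta$ has a retraction.

For each vertex of $T$, remove small balls around its two copies in $M\sqcup-M$ and identify the two spheres. Run a $P_0$-strand through the sphere. Attach it to nearby projective strands, by a section on one side and a retraction on the other. By (Z1), the correlation function is unchanged. The manifold is now the double of $M^\circ$, the complement of the balls in $M$.

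Let $H$ be the complement of a thin neighbourhood of the 1-skeleton. Then $M^\circ$ is $H$ with one 2-handle for each edge. So the double of $M^\circ$ is obtained from the double of $H$ by surgery on the meridians of the edges. By (Z2), we replace these surgeries by ordinary components, each joined to a nearby projective strand.

Finally cut the double of $H$ along the doubled faces, using (Z1). Each face contributes the finite-dimensional super vector space $\operatorname{Hom}(\mathbf 1,P)$, where $P$ is the total colour crossing its double. Each tetrahedron leaves a 3-sphere containing a local graph with four free coupons. Its correlation function is the tensor of that tetrahedron. $\square$

### 4.2 Chern–Simons theory as a finite lattice model

Two unitary modular categories $\mathcal B$ and $\mathcal C$ have the same *Witt class* if $\mathcal B\boxtimes\mathcal C^{\rm rev}$ is the centre of a fusion category [DMNO]. We write the group of Witt classes additively.

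**Theorem 1.** *The following categories are realizable:*

1. *$\mathcal C(\mathfrak g,k)$, for every simple Lie algebra $\mathfrak g$ and every level $k\ge1$;*
2. *every pointed unitary modular category;*
3. *every unitary modular category whose Witt class lies in the subgroup generated by these, and every Galois conjugate of such a category.*

For the unitary categories in this list we thus have $|Z(T)|=|RT(M)|$, and $Z(T,G)/Z(T)=RT(M,G)/RT(M)$ whenever $RT(M)\ne0$.

*Proof.* **Realizable classes form a group.** Realizability is preserved by Deligne products. It is preserved by $\mathcal C\mapsto\mathcal C^{\rm rev}$, which reverses the orientation. It is also preserved by automorphisms of $\mathbb C$, applied to the tensors. A change in the sign of $\mathcal D$ only multiplies $RT(M,G)$ by a sign independent of $G$.

The centre of a spherical fusion category is realizable: apply Lemma 2 to $G$ in $M$ and to the graph of Proposition 4 in $-M$.

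Suppose that $\mathcal C$ is realizable and that $\mathcal B\boxtimes\mathcal C^{\rm rev}=\mathcal Z(\mathcal F)$, with $\mathcal B$ and $\mathcal C$ unitary. Then $\mathcal F$ is pseudo-unitary, and the equivalence is ribbon for its positive spherical structure. So $\mathcal B\boxtimes\mathcal C^{\rm rev}$ is realizable, and so is $\mathcal B\boxtimes\mathcal C^{\rm rev}\boxtimes\mathcal C$. In the model for the latter, insert the graph of Proposition 4 for $\mathcal C^{\rm rev}\boxtimes\mathcal C=\mathcal Z(\mathcal C)$. The result is a model for $\mathcal B$.

Thus realizability of a unitary category depends only on its Witt class, and the realizable classes form a group $\mathcal R$.

**The quantum groups.** Put $x(\mathfrak g,k)=[\mathcal C(\mathfrak g,k)]-[\mathcal P]$, and let $\mathcal W$ be the group generated by these classes, including those of level zero.

Let $\mathcal Y$ be as in Section 3.1, with $n$ even. Apply Lemma 2 to the graph of Proposition 3 in $M$ and the graph of Proposition 4 in $-M$. This shows that $\mathcal C'$ is realizable. By Remark 1, we obtain
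$$2\mathcal W\subset\mathcal R,\qquad\text{and}\qquad x(\mathfrak g,k)\in\mathcal R\ \text{ or }\ x(\mathfrak g,k)+x(\mathfrak{sl}_2,0)\in\mathcal R.\tag{8}$$

**The abelian theories.** For an even lattice, write $[\,\cdot\,]$ for the class of its abelian theory. It does not change on passing to a sublattice of finite index. Let $\langle m\rangle$ be the lattice of rank one whose generator has squared length $m$.

The group of pointed classes is a direct sum over primes [DMNO, §5.3]. Its part at $2$ has exponent $8$ and is generated by $[\langle2\rangle]$ and $[\langle4\rangle]$. Its part at an odd prime $p$ is generated by the two classes of quadratic forms on $\mathbb Z/p$, which are Galois conjugate.

At level zero, $\mathcal C(\mathfrak g,0)$ is trivial, so $x(\mathfrak g,0)=-[\sqrt{h^\vee}\,\mathsf Q]$. In types $A_1$ and $D_5$ this gives
$$x(\mathfrak{sl}_2,0)=-[\langle4\rangle],\qquad x(\mathfrak{so}_{10},0)=-[\sqrt8\,D_5]=-5[\langle2\rangle],$$
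where we used $\sqrt8\,D_5\subset\sqrt2\,\mathbb Z^5$. So $\mathcal W$ contains the whole part at $2$.

For $(\mathfrak{sl}_2,2)$, the group $\mathsf D$ is $\mathbb Z/8$. Hence $y=[\mathcal C(\mathfrak{sl}_2,2)]$ lies in $\mathcal W$. The conformal embedding $\mathfrak{so}_3\oplus\mathfrak{so}_3\subset\mathfrak{so}_6$ gives
$$2y=[D_3]=[2D_3]=3[\langle4\rangle].$$
So $[\langle4\rangle]=6y\in2\mathcal W\subset\mathcal R$. By (8), we conclude that $\mathcal W\subset\mathcal R$.

For $(\mathfrak{sl}_p,0)$, with $p$ an odd prime, the group $\mathsf D$ has order $p^p$. This is not a square, so the class of $\mathcal P$ is one of the two classes on $\mathbb Z/p$. That class lies in $\mathcal R$, and so does its Galois conjugate. Hence all pointed classes lie in $\mathcal R$.

Finally, $[\mathcal C(\mathfrak g,k)]=x(\mathfrak g,k)+[\mathcal P]\in\mathcal R$. $\square$

### 4.3 The phase

**Proposition 5 (The phase is necessary).** *If a finite lattice model satisfies $Z(T)=RT_{\mathcal C}(M)$ for all $T$, then $\kappa_{\mathcal C}=\pm1$. In particular there is no such model for $SU(2)$ at any level $k\ge1$.*

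*Proof.* Let $M_m$ be the torus bundle over the circle whose monodromy is the $m$-th power of a Dehn twist. It is obtained by surgery on the Borromean rings with framings $(0,0,m)$. For $m>0$ and a suitable orientation,
$$RT_{\mathcal C}(M_m)=\kappa_{\mathcal C}^{-1}\sum_a\theta_a^m .$$
Let $m$ be a large multiple of the orders of the $\theta_a$, and triangulate $M_m$ as a cover of $M_1$. Order the vertices of each cyclic cover $M_{mj}$ first by their images in $M_m$. The local tensors are then periodic, so $Z(M_{mj})$ is the supertrace of the $j$-th power of a fixed even matrix.

If this sequence is constant, its value is the difference between the even and odd multiplicities of the eigenvalue $1$. It is therefore an integer. Hence $\kappa_{\mathcal C}^{-1}\operatorname{rank}\mathcal C$ is an integer, and $\kappa_{\mathcal C}=\pm1$. For $SU(2)$ we have $\kappa_{\mathcal C}=e^{2\pi ic/8}$ with $c=3k/(k+2)\in[1,3)$, so $\kappa_{\mathcal C}$ is not real. $\square$

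**Remark 2.** It is conjectured that Chern–Simons theories represent every unitary Witt class [DMNO, BCPT]. If so, Theorem 1 covers all unitary modular categories. We do not prove this conjecture. We also leave open whether the Grassmann variables can be removed, and whether $\xi(T)$ can be chosen to be exactly the factor attached to a framing of $M$. The topological invariance of our models comes from cancellations between even and odd states, and we do not claim that their tensors satisfy the Pachner moves as local identities.
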